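# Complemented subspaces of Rosenthal operator spaces without bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every complemented subspace of $L_p$, $1<p<\infty$, has a basis, and the proof rests on the Lindenstrauss–Rosenthal alternative. Junge, Nielsen and Oikhberg showed that this alternative fails for operator spaces. We prove that no substitute for it can yield bases: for $2<p<\infty$ their space $X_{p,c_p}$, which is completely complemented in $L_p(C_p)$, has completely complemented subspaces without a completely bounded basis. The obstruction is an integer valued index, made rigid by an expander. The same construction gives uniformly complemented finite dimensional subspaces of $L_p$ with unbounded basis constants. It also gives a superreflexive complex Banach space with an unconditional basis and a complemented subspace which has no Schauder basis.

## Introduction

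In 1969 Lindenstrauss and Rosenthal [LR] proved that a complemented subspace of $L_p$ is Hilbertian or an $\mathcal L_p$-space. Johnson, Rosenthal and Zippin [JRZ] deduced that it has a basis. Thus the many examples which grew out of Rosenthal's inequality [R, Sc, BRS] all have the same local structure. Junge, Nielsen, Ruan and Xu [JNRX] developed an operator space version of this theory and used it to construct completely bounded bases.

Junge, Nielsen and Oikhberg [JNO] then found that the alternative itself does not survive. Their Rosenthal operator space $X_{p,c_p}$ is completely complemented in a noncommutative $L_p$-space, but it cannot be paved by sums of rectangular Schatten classes. This leaves open whether a longer list of finite dimensional models would give a structure theory, and whether its main consequence, the existence of bases, remains true.

Our main result, Theorem 4.1, settles the second question and rules out every list of models having uniformly good bases. *For $2<p<\infty$ the space $X_{p,c_p}$ has a completely complemented subspace $X$ which cannot be paved by finite dimensional spaces with uniformly bounded cb-basis constants. Neither $X$ nor $X\oplus\ell_p$ has a cb-basis.* The approximation property is not the reason, since $X$ has a completely unconditional finite dimensional decomposition.

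The construction has two consequences for Banach spaces. *For $1<p<\infty$, $p\ne2$, there are uniformly complemented finite dimensional subspaces of $L_p$ whose basis constants tend to infinity* (Theorem 5.1). *A complemented subspace of a superreflexive space with an unconditional basis need not have a Schauder basis* (Theorem 5.2). The classical question [LT, Problem 1.d.5] asks only whether an unconditional basis is inherited. What we believe to be new is the absence of any basis. Scalars are complex throughout, and the proof uses this.

Spaces with large basis constants were first found by Gluskin [G] and Szarek [Sz1]. Szarek [Sz2] built from such blocks a space with the bounded approximation property and no basis, and we borrow his way of assembling the blocks. Those random spaces are not obtained as complemented subspaces of lattices. Hilbertian operator spaces without cb-bases appear in Oikhberg–Ricard [OR], and Huang and Xu [HX] recently constructed $\mathcal{OL}_p$-spaces without cb-bases. In both cases an approximation property fails.

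Our index is the Bott index of almost commuting matrices [V, C]. Its role as a local invariant, and as an obstruction to localized bases, is familiar from the quantum Hall effect [K, HL]. The weights are modelled on the tensor products of Rosenthal spaces in [Sc], and the use of Stein's inequality follows [BRS].

The paper is arranged as follows. In Section 1 we construct weighted spaces over a many-sheeted covering of a plane domain, together with a projection $Q$. In Section 2 we show that bounded operators on these spaces act locally at most places. In Section 3 we attach an integer to each bounded projection. It is unchanged by rank one steps, but takes different values at $0$ and at $Q$. Section 4 treats operator spaces and Section 5 treats Banach spaces.

## 0. Notation and preliminaries

We use the operator space conventions of [P] and [JNO]. Unless otherwise stated, $2<p<\infty$ and $s=p/2$. The letter $c$ denotes constants depending only on $p$, and $|h|$ is the norm in a Hilbert space.

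A map $T$ is completely bounded exactly when $\mathrm{id}_{S_p}\otimes T$ is bounded, with the same norm. The norms of $\sum x_k\otimes e_k$ in $S_p[C_p]$ and $S_p[R_p]$ are
$$\Big\|\Big(\sum x_k^*x_k\Big)^{1/2}\Big\|_p\quad\text{and}\quad\Big\|\Big(\sum x_kx_k^*\Big)^{1/2}\Big\|_p .$$
Every bounded map on $C_p$ or $R_p$ is completely bounded with the same norm.

The space $X_{p,c_p}(\sigma)$ is the closed span of the vectors $(e_n,\sigma_ne_n)$ in $\ell_p\oplus_pC_p$. Assume that $0<\sigma_n\le1$, $\sigma_n\to0$ and $\sum\sigma_n^{2p/(p-2)}=\infty$. Then this space does not depend on $\sigma$, up to complete isomorphism, and it is completely isomorphic to a completely complemented subspace of $L_p(C_p)$ [JNO, Theorem 1.3 and Proposition 2.1]. We denote it by $X_{p,c_p}$.

The *cb-basis constant* of a basis is the supremum of the cb-norms of its partial sum projections. A *cb-basis* is a basis for which this constant is finite. A space is *paved* by a family of finite dimensional subspaces if every finite dimensional subspace lies in a member of the family. By a small perturbation, a basis with constant $K_0$ can be changed into one with constant at most $2K_0$ such that a given finite dimensional subspace lies in the span of an initial segment. The same holds for cb-bases.

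We need three known results.

* The Rademacher projection is bounded on $L_p(S_p)$-valued functions. If $\mathbb E_y$ are conditional expectations from one monotone family and $r_y$ are Rademacher functions, then $\|\sum r_y\mathbb E_yg_y\|_p\le c\|\sum r_yg_y\|_p$ for $g_y\in L_p(S_p)$. This is the Bourgain–Stein inequality [HNVW, Chapter 4].
* The noncommutative Khintchine inequality [L] states that $\|\sum r_yx_y\|_{L_p(S_p)}$ is equivalent to the maximum of the column and row norms above.
* There is $0<c_0\le1$ such that arbitrarily large finite sets $F$ carry permutations $\pi_+,\pi_-$ with
$$|\pi_+A\,\triangle\,A|+|\pi_-A\,\triangle\,A|\ge c_0|A|\quad\text{whenever }|A|\le|F|/2. \tag{0.1}$$
One may take $SL_2$ of a prime field with its two elementary generators [Lu].

If a matrix $e$ satisfies $\|e^2-e\|<1/4$, it has no eigenvalue with real part $1/2$. We let $\operatorname{rk}e$ be the number of its eigenvalues with real part greater than $1/2$, counted with multiplicity. This number is constant along continuous paths of such matrices. Passing along a segment gives
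$$\|e^2-e\|\le\tfrac18,\quad\|f^2-f\|\le\tfrac18,\quad\|e-f\|\le\tfrac12\quad\Longrightarrow\quad\operatorname{rk}e=\operatorname{rk}f. \tag{0.2}$$

## 1. The weighted spaces and their basic properties

In Sections 1–3 we fix $p$ and $K\ge1$, and put $K_1=20K$.

Identify $S^2$ with $\mathbb R^2\cup\{\infty\}$. Let $b_0(x)=\frac12(1+\sum_{a=1}^3x_a\kappa_a)$, where the $x_a$ are the coordinates on the sphere and the $\kappa_a$ are the Pauli matrices. Compose $b_0$ with a map of $S^2$ which is homotopic to the identity and collapses the complement of the open unit disc. We get a continuous function $b$, whose values are rank one projections in $M_2$, and which equals a constant $b_\infty$ outside that disc.

We shall use the following identity. Let $b_\infty$ and $b_\infty+\beta$ be projections, let $T$ commute with $b_\infty$, and put $e=b_\infty+\beta T$. Then
$$e^2-e=\beta[T,\beta]T+\beta^2(T^2-T). \tag{1.1}$$

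**Lemma 1.1.** *There are finite sets $Z_j\subset S^2$ and orthogonal projections $q_j$ on $\ell_2(Z_j)$ such that:*

*(i) $\|[q_j,f]\|\to0$ for every $f\in C(S^2)$;*

*(ii) for large $j$, the operator $e=b_\infty+(b-b_\infty)q_j$ on $\ell_2(Z_j)\otimes\mathbb C^2$ satisfies $\|e^2-e\|\le1/8$ and $\operatorname{rk}e=|Z_j|+1$.*

**Proof:** Let $J_1,J_2,J_3$ be the spin $j$ matrices on $\mathbb C^{2j+1}$, so that $\sum J_a^2=j(j+1)$. Let $\zeta_x$ be a unit eigenvector of $\sum x_aJ_a$ for the eigenvalue $j$. For the invariant probability $\mu$ on $S^2$ put
$$\Phi(f)=(2j+1)\int f(x)\,\zeta_x\zeta_x^*\,d\mu(x).$$
By covariance $\Phi(1)=1$, and $\Phi(x_a)$ is a fixed multiple of $J_a$. Taking the trace of $\sum J_a\Phi(x_a)$ shows that $\Phi(x_a)=J_a/(j+1)$. By Carathéodory's theorem these four identities also hold for some probability $\mu$ with finite support $Z_j$, which we use from now on.

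The map $Vh=(\sqrt{(2j+1)\mu\{x\}}\,\langle h,\zeta_x\rangle)_x$ is an isometry into $\ell_2(Z_j)$, and $V^*fV=\Phi(f)$. Put $q_j=VV^*$. Since
$$\sum_aV^*x_a(1-q_j)x_aV=1-\frac{j}{j+1},$$
we have $\|[q_j,x_a]\|\to0$. The Stone–Weierstrass theorem gives (i).

By (i) and (1.1), $\|e^2-e\|\to0$ uniformly along a homotopy from $b$ to $b_0$, with $b_\infty$ kept fixed. So we may compute the rank with $b_0$. The range of $1-q_j$ is invariant under $e$ and contributes $|Z_j|-(2j+1)$. On the quotient, $e$ acts as $\frac12(1+(j+1)^{-1}\sum J_a\otimes\kappa_a)$. The matrix $\sum J_a\otimes\kappa_a$ has the eigenvalue $j$ with multiplicity $2j+2$ and the eigenvalue $-j-1$ with multiplicity $2j$. This proves (ii). $\square$

Next we construct a covering. Let $F,\pi_\pm$ satisfy (0.1). Write the permutation matrices of $\pi_\pm$ as $e^{iA_\pm}$, with $A_\pm$ selfadjoint and $\|A_\pm\|\le\pi$. For $x=(x',x'')\in\mathbb R^2$ put
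$$u(x)=e^{ix'A_\pm}\quad\text{if }0\le x'\le1\text{ and }\pm x''\ge10,$$
and put $u(x)=1$ at all other points of $S^2$. The *frame* at $x$ is the unordered set of lines $\mathbb Cu(x)e_v$, $v\in F$, in $\ell_2(F)$.

The frame depends continuously on $x$ in
$$O=\mathbb R^2\setminus([0,1]\times\{-10,10\}).$$
Hence the pairs consisting of a point of $O$ and a line of its frame form a covering $\widetilde O$ of $O$. Its fibre over the origin is $F$. Let $\gamma_\pm$ be the circles with centres $(0,\pm10)$ which pass through the origin. With suitable orientations, the lift of $\gamma_\pm$ starting at $v$ ends at $\pi_\pm v$. Discs of radius $4$ centred on these circles lie in $O$.

Choose $0<\delta<1/10$ so that $b$ oscillates by at most $(512K_1^2)^{-1}$ on sets of diameter $3\delta$. Consider the half-open squares of the grid of mesh $\delta$ which come within distance $2$ of $\gamma_+\cup\gamma_-$. We call them *cores*, and let $n_0$ be their number. The *cell* of a core is the concentric open square of side $2\delta$. Colour the cells with four colours, according to the parities of their positions. Cells of the same colour are then disjoint.

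Let $\mathcal I$ be the set of the $n_0|F|$ lifts of cells to $\widetilde O$. Each lifted cell meets at most nine lifted cells, itself included. Put
$$\varepsilon=(96\,n_0^2K_1)^{-1},$$
choose $\Lambda\ge1$ with
$$\varepsilon^2\Lambda^{1-1/s}\ge2K_1^2, \tag{1.2}$$
and put $B=1+\Lambda^8$. For each cell fix a continuous *height function* with values in $[1,\Lambda]$, equal to $\Lambda$ on the core and to $1$ outside a compact subset of the cell.

A *site* is a pair consisting of a point of $Z_j$ and a line of its frame. The set $\Sigma$ of sites indexes an orthonormal basis of
$$H=\ell_2(Z_j)\otimes\ell_2(F).$$
We put $Q=q_j\otimes1$. For $i\in\mathcal I$, let $P_i$ and $R_i$ be the coordinate projections onto the sites in the lifted core and in the lifted cell. Thus $P_i\le R_i$, and the $P_i$ are mutually orthogonal.

Put $k=\lceil|F|^{2/3}\rceil$ and $D=|F|/k$. A *label* is a triple (colour, $\alpha$, $a$) with $\alpha\in\{1,2\}$ and $1\le a\le k$. Its first two entries form its *type*. Each $i\in\mathcal I$ will receive two labels $\ell_1(i),\ell_2(i)$, having the colour of $i$ and second entries $1$ and $2$. They are chosen in Section 2. A site carries the labels of all lifted cells containing it, so it has at most one label of each of the eight types.

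Fix a continuous $\varphi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $t\ge1$ and $\omega\in[0,1]$ put $\xi_t(\omega)=t\varphi(t\omega)$. Then
$$\xi_1=1,\qquad1\le\textstyle\int\xi_t\le2,\qquad\|\xi_t\|_s\ge t^{1-1/s}.$$
Let $\Omega$ be the product of copies of $[0,1]$ indexed by the labels. If $t_i(y)$ denotes the height of the site $y$ in the lifted cell $i$, define
$$w_y(\omega)=1+\prod_{i\ni y}\ \prod_{\alpha=1}^2\xi_{t_i(y)}(\omega_{\ell_\alpha(i)}).$$
We have $1\le w_y\le B$ and $\mathbb Ew_y\le257$. Let $W(\omega)$ be the diagonal operator on $H$ with entries $w_y(\omega)$.

**Proposition 1.2.** *If $j$ is large enough, independently of $F$ and of the labels, then*
$$\|W(\omega)^{1/2}QW(\omega)^{-1/2}\|\le2\quad\text{for all }\omega\in\Omega.$$

**Proof:** The operator $W(\omega)^{1/2}$ is multiplication by a function $G:S^2\to B(\ell_2(F))$, which equals $\sqrt2$ outside the cells. Locally, $G$ is a diagonal matrix conjugated by a $\pi$-Lipschitz unitary function. Hence its bound and its modulus of continuity depend only on $\delta$, $\Lambda$ and the fixed height functions.

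We can therefore approximate $G$ uniformly by sums $\sum\psi_m(x)G(x_m)$, with a finite partition of unity $(\psi_m)$ that is independent of $F$, of the labels and of $\omega$. Since $[Q,\psi_m\otimes G(x_m)]=[q_j,\psi_m]\otimes G(x_m)$, Lemma 1.1 gives $\|[Q,W(\omega)^{1/2}]\|\le1$ for large $j$. As $W(\omega)\ge1$, the assertion follows. $\square$

We now fix $j$ so large that Proposition 1.2 and Lemma 1.1(ii) hold, and so that
$$\|1_{\rm core}\,q_j\,(1-1_{\rm cell})\|\le\varepsilon\quad\text{for each of the }n_0\text{ cells}. \tag{1.3}$$
This is possible by Lemma 1.1(i). Only $F$ and the labels remain to be chosen.

**Proposition 1.3.** *Put $f_y=(w_y-1)^{1/2}$, so that $1\le\|f_y\|_2\le16$. There are functions $f_y'$ with $\|f_y'\|_2=1$ and $\mathbb Ef_yf_y'=1$ such that*
$$g\longmapsto\sum_{y\in\Sigma}r_yf_y\,\mathbb E(r_yf_y'g)$$
*is a projection of cb-norm at most $c$ on $L_p(\Omega\times\{\pm1\}^\Sigma)$.*

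**Proof:** If a site has no label of some type, give it an arbitrary one with height $1$. Then $f_y$ is a product of eight factors $\xi_t(\omega_\ell)^{1/2}$, one of each type. Define $f_y'$ by replacing each factor by $t^{1/2}1_{[0,1/t]}(\omega_\ell)$. The two normalizations are immediate.

After applying the Rademacher projection, we have to bound $\sum r_yg_y\mapsto\sum r_yf_y\mathbb E(f_y'g_y)$ for $g_y\in L_p(\Omega;S_p)$. This map is a composition of eight maps, one for each type. Fix a type, and let $\ell$ and $t$ be the corresponding label and height of $y$. Put $\tau=\min(1,2/t)$. Let $\mathbb E_\tau$ be the conditional expectation on $[0,1]$ which averages over $[0,\tau]$ and changes nothing elsewhere. The map in question acts on $g_y$ in five steps:

1. integrate out the coordinates of this type which precede $\ell$;
2. integrate out those which follow $\ell$;
3. multiply by $1_{[0,1/t]}(\omega_\ell)$;
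4. apply $\mathbb E_\tau$ in every coordinate of this type;
5. multiply by $t\tau\,\varphi(t\omega_\ell)^{1/2}$, which is at most $2$.

Each of steps 1, 2 and 4 uses a monotone family of conditional expectations, so the Bourgain–Stein inequality applies. Steps 3 and 5 are bounded by the contraction principle. $\square$

## 2. The local structure of bounded operators

We regard a finite sequence $\mathbf h=(h_1,\dots,h_m)$ in a Hilbert space as an operator on $\ell_2^m$, and write $\|\mathbf h\|_2,\|\mathbf h\|_p,\|\mathbf h\|_\infty$ for its Schatten norms. For a sequence in $H$ put
$$N(\mathbf h)=\Big\|\sum_{i}\sum_y|h_i(y)|^2w_y\Big\|_{L_s(\Omega)}^{1/2}.$$
If $H'$ is an auxiliary finite dimensional Hilbert space, we extend $N$ to $H\oplus H'$ by treating an orthonormal basis of $H'$ as sites of weight $1$ with no labels. Then $N$ is a norm, and $\|\mathbf h\|_2\le N(\mathbf h)\le B^{1/2}\|\mathbf h\|_2$.

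Let $\Theta\ge1$. An operator $T$ on $H$ is called *$(K,\Theta)$-admissible* if there is an operator $\widetilde T$ on some $H\oplus H'$ such that the compressions of $\widetilde T$ and $\widetilde T^2$ to $H$ both equal $T$, and
$$N(\widetilde T\mathbf h)\le K\,N(\mathbf h)+\Theta\|\mathbf h\|_p\quad\text{for all }\mathbf h. \tag{2.1}$$
In particular $\|\widetilde T\|\le M$, where $M=KB^{1/2}+\Theta$. Compressions of basis projections will turn out to be admissible.

The *mass* of $\mathbf h$ on a label is the sum of $|h_i(y)|^2$ over all $i$ and all sites $y$ carrying that label.

**Lemma 2.1.** *There is $\theta=\theta(p,\Lambda)>0$ with the following property. If the mass of $\mathbf h$ on every label is at most $\theta\|\mathbf h\|_2^2$, then $N(\mathbf h)\le18\|\mathbf h\|_2$.*

**Proof:** Assume $\|\mathbf h\|_2=1$, and let $Y=\sum_{i,y}|h_i(y)|^2w_y$. Then $0\le Y\le B$ and $\mathbb EY\le257$. The weights of two sites without a common label are independent, so $\operatorname{Var}Y\le8\theta B^2$. Hence
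$$\mathbb E|Y-\mathbb EY|^s\le B^{s-1}\mathbb E|Y-\mathbb EY|\le B^s\sqrt{8\theta}.$$
For small $\theta$ this gives $\|Y\|_s\le258$. $\square$

Let $\Gamma$ be a relation on the set of labels. We call $i\in\mathcal I$ *$\Gamma$-exceptional* if there are lifted cells $i',i''\ne i$, possibly equal, which meet each other, and indices $\alpha',\alpha''$, such that
$$\ell_{\alpha'}(i')\in\Gamma(\ell_1(i))\quad\text{and}\quad\ell_{\alpha''}(i'')\in\Gamma(\ell_2(i)).$$

**Lemma 2.2.** *Let $d\ge1$ and $\eta>0$. If $F$ is large enough, the labels can be assigned so that:*

*(i) each label belongs to at most $2n_0D$ lifted cells;*

*(ii) for every relation $\Gamma$ whose in-degrees and out-degrees are at most $d$, there are at most $\eta|F|/2$ $\Gamma$-exceptional cells.*

**Proof:** Choose the last entries of all the labels $\ell_\alpha(i)$ independently and uniformly. Chernoff's inequality gives (i) with probability tending to $1$. The probability that five cells have the same pair of labels is at most $(n_0|F|)^5k^{-8}$, which tends to $0$.

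Fix $\Gamma$ and $i$. If $i$ is exceptional with $(i',\alpha')=(i'',\alpha'')$, then $\ell_2(i)\in\Gamma^{-1}\Gamma(\ell_1(i))$. This has probability at most $d^2/k$. There are at most $36n_0|F|$ other choices of $(i',\alpha',i'',\alpha'')$, and each succeeds with probability at most $d^2/k^2$. So $i$ is exceptional with probability $o(1)$, uniformly in $\Gamma$.

Let $Y_\Gamma$ be the number of distinct pairs $(\ell_1(i),\ell_2(i))$ with $i$ exceptional. Then $\mathbb EY_\Gamma=o(|F|)$. Changing the labels of one cell changes $Y_\Gamma$ by $O(d^2)$. Indeed, apart from its own pair, that cell occurs in at most $72$ choices of $(i',\alpha',i'',\alpha'')$, and each choice accounts for at most $d^2$ pairs.

By the bounded differences inequality [M], the probability that $Y_\Gamma>\eta|F|/8$ is exponentially small in $|F|$. The number of relations $\Gamma$ is $\exp(O(dk\log k))=\exp(o(|F|))$. Hence, with probability tending to $1$, we have $Y_\Gamma\le\eta|F|/8$ for every $\Gamma$. Since each pair belongs to at most four cells, (ii) follows. $\square$

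**Proposition 2.3.** *Let $\Theta\ge1$ and $\eta>0$. If $F$ is large enough, the labels can be assigned so that the following holds. Whenever $\widetilde T$ satisfies (2.1), all but at most $2\eta|F|$ cells $i\in\mathcal I$ satisfy*
$$\|\widetilde TR_i\|\le K_1\quad\text{and}\quad\|P_i\widetilde T(1-R_i)\|\le\varepsilon. \tag{2.2}$$

**Proof:** Put $\theta_1=\theta\varepsilon^2\eta/32$ and $d=16n_0|Z_j|M^2/\theta_1$, and take the labels from Lemma 2.2.

Suppose that $\mathbf h=(h_1,\dots,h_m)$ satisfies the hypothesis of Lemma 2.1, that $\|\mathbf h\|_\infty\le3M$, and that $|h_i|^2\ge\varepsilon^2/2$ for all $i$. Since $p>2$, (2.1) gives
$$N(\widetilde T\mathbf h)\le18K\|\mathbf h\|_2+3M\Theta m^{1/p}<K_1\|\mathbf h\|_2 \tag{2.3}$$
as soon as $m$ exceeds a bound which is independent of $F$. We contradict (2.3) if either inequality in (2.2) fails for $\eta|F|$ cells.

Assume that the first inequality fails for $\eta|F|$ cells. For each of them choose a unit vector $h_i=R_ih_i$ with $|\widetilde Th_i|>K_1$. Vectors of the same colour are orthogonal, so $\|\mathbf h\|_\infty\le2$. The mass on a label is at most $18n_0D=o(|F|)$. Thus (2.3) applies for large $F$. But $N(\widetilde T\mathbf h)\ge\|\widetilde T\mathbf h\|_2>K_1\|\mathbf h\|_2$.

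Now assume that the second inequality fails on a set $I$ of at least $\eta|F|$ cells. For $i\in I$ choose a unit vector $g_i=P_ig_i$ such that
$$v_i=(1-R_i)\widetilde T^*g_i\quad\text{satisfies}\quad|v_i|>\varepsilon.$$
The $g_i$ are orthonormal. Hence $\sum_i|v_i(y)|^2\le M^2$ for each site $y$, and the sequence $(\widetilde T^*g_i)$ has operator norm at most $M$. Splitting into colours shows that $(R_i\widetilde T^*g_i)$ has operator norm at most $2M$. Therefore $\|(v_i)\|_\infty\le3M$.

Define $\ell'\in\Gamma(\ell)$ to mean that the vectors $v_i$, for those $i\in I$ which have the label $\ell$, together have mass at least $\theta_1D$ on $\ell'$. We use Lemma 2.2(i) to bound the degrees. For fixed $\ell$ the sum of these masses is at most $8\cdot2n_0D\cdot M^2$. For fixed $\ell'$ it is at most $2\cdot2n_0D|Z_j|\cdot M^2$. So all degrees of $\Gamma$ are at most $d$, and at least $\eta|F|/2$ members of $I$ are not exceptional.

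Let $G_\ell$ be the coordinate projection onto the sites having no label in $\Gamma(\ell)$. If $i$ is not exceptional, no site outside the cell $i$ has both a label in $\Gamma(\ell_1(i))$ and a label in $\Gamma(\ell_2(i))$. Consequently
$$|G_{\ell_1(i)}v_i|^2+|G_{\ell_2(i)}v_i|^2\ge|v_i|^2>\varepsilon^2 .$$
There are $8k$ labels. Hence there are a label $\ell$ and a set $I'\subset I$ of at least $\eta D/16$ cells with this label such that the vectors $h_i=G_\ell v_i$, $i\in I'$, satisfy $|h_i|^2\ge\varepsilon^2/2$. Their mass on any label is less than $\theta_1D\le\theta\|\mathbf h\|_2^2$. Since $D\to\infty$, (2.3) applies for large $F$.

On the other hand, $\langle\widetilde Th_i,g_i\rangle=|h_i|^2$, and therefore
$$|P_i\widetilde Th_i|^2\ge|h_i|^4\ge\tfrac12\varepsilon^2|h_i|^2.$$
Every site $y$ in the core of a cell $i\in I'$ satisfies $\mathbb E(w_y\mid\omega_\ell)\ge\xi_\Lambda(\omega_\ell)$. Taking this conditional expectation and using (1.2), we obtain
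$$N(\widetilde T\mathbf h)^2\ge\tfrac12\varepsilon^2\|\mathbf h\|_2^2\,\|\xi_\Lambda\|_s\ge K_1^2\|\mathbf h\|_2^2 .$$
This contradicts (2.3). $\square$

## 3. An index for admissible operators

**Theorem 3.1.** *Let $2<p<\infty$ and $K\ge1$, and let $B$ be as in Section 1. For every $\Theta\ge1$, the set $F$ and the labels can be chosen so that there is no sequence*
$$0=T_0,\ T_1,\ \dots,\ T_m=Q$$
*of $(K,\Theta)$-admissible operators with $\operatorname{rank}(T_{t+1}-T_t)\le1$ for all $t$.*

We stress that $B$ does not depend on $\Theta$.

**Proof:** Say that $i\in\mathcal I$ is *near* $v\in F$ if its core meets a lifted disc of radius $2$ centred on one of the lifts of $\gamma_\pm$ starting at $v$. Each $i$ is near at most $n_1$ points of $F$, where $n_1$ does not depend on $F$. To see this, divide the circles into short arcs. For a given arc and a given cell close to it, path lifting gives a bijection between $F$ and the lifts of that cell.

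Apply Proposition 2.3 with $\eta=c_0/(80n_1)$. Let $T$ be admissible, and fix $\widetilde T$. Call $v$ *good* if all cells near $v$ satisfy (2.2). At most $c_0|F|/40$ points are bad.

*Step 1. A local index.* Put
$$T^\flat=\sum_{i\in\mathcal I}P_iTR_i .$$
Let $\tilde z\in\widetilde O$ lie over a point $z$ of one of the circles. Let $\beta=\beta_{\tilde z}$ be the $M_2$-valued function on the sites which equals $b(x-z)-b_\infty$ on the lifted unit disc centred at $\tilde z$, and vanishes elsewhere. Then $\|\beta\|\le1$. On $H\otimes\mathbb C^2$ define
$$e_{\tilde z}(T)=b_\infty+\beta_{\tilde z}T^\flat .$$
This matrix depends continuously on $\tilde z$. We claim that
$$\|e_{\tilde z}(T)^2-e_{\tilde z}(T)\|\le1/8 \tag{3.1}$$
if $\tilde z$ lies on a lift of $\gamma_\pm$ starting at a good point.

Let $\Pi$ be the sum of the $P_i$ over the cores meeting the lifted disc of radius $2$ centred at $\tilde z$. There are at most $n_0$ of them. Since $\delta<1/10$, the operators $\beta$, $\beta T^\flat$ and $\beta(T^\flat)^2$ are unchanged by right multiplication by $\Pi$. From (2.2) we get
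$$\|\Pi T^\flat\|\le4K_1,\qquad\|\Pi(\widetilde T-T^\flat)\|\le n_0\varepsilon,\qquad\|\widetilde T\Pi\|\le n_0K_1 .$$
For the first estimate, note that the terms of one colour form a direct sum.

The same splitting into colours, and the choice of $\delta$, give
$$\|[\Pi T^\flat,\beta]\|\le4\cdot2K_1\cdot(512K_1^2)^{-1}.$$
Hence $\|\beta[T^\flat,\beta]T^\flat\|\le1/16$.

Next, since $\widetilde T^2$ and $\widetilde T$ have the same compression to $H$,
$$\beta(T^\flat)^2=\beta T^\flat\Pi T^\flat\Pi\ \approx\ \beta T^\flat\widetilde T\Pi\ \approx\ \beta\widetilde T^2\Pi=\beta\widetilde T\Pi\ \approx\ \beta T^\flat .$$
The three errors are at most $4K_1n_0\varepsilon$, $n_0^2K_1\varepsilon$ and $n_0\varepsilon$. Their sum is at most $6n_0^2K_1\varepsilon=1/16$. Now (3.1) follows from (1.1).

For a good point $v$, regarded as a point over the origin, define
$$\operatorname{ind}_vT=\operatorname{rk}e_v(T)-\dim H\in\mathbb Z .$$
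Moving $\tilde z$ along the lifted circles shows that $\operatorname{ind}_vT=\operatorname{ind}_{\pi_\pm v}T$ whenever both points are good.

*Step 2. A global index.* Let $A$ be a union of level sets of $v\mapsto\operatorname{ind}_vT$, with $|A|\le|F|/2$. Every point of $\pi_\pm A\setminus A$ is bad. So (0.1) gives $c_0|A|\le4c_0|F|/40$, that is, $|A|\le|F|/10$.

If all level sets had at most $|F|/2$ points, then each would have at most $|F|/10$ points. Some union of them would then have size in $(|F|/10,|F|/2]$, which is impossible. Thus one level set has more than $|F|/2$ points, and the others have at most $|F|/10$ points together. The large level set therefore has at least $4|F|/5$ points. We denote the value of the index on it by $\operatorname{Ind}T$.

*Step 3. Rank one steps.* Let $T$ and $T'$ be admissible with $\operatorname{rank}(T-T')\le1$. Then
$$\sum_i\|P_i(T-T')\|^2\le4M^2 .$$
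So at most $4M^2/\varepsilon^2$ cells have $\|P_i(T-T')\|>\varepsilon$. If $F$ is large, these cells are near at most $|F|/10$ points. Choose a point $v$ which is not one of them and which belongs to the large level sets of both $T$ and $T'$. Then $\|e_v(T)-e_v(T')\|\le n_0\varepsilon$, and (0.2) gives $\operatorname{Ind}T=\operatorname{Ind}T'$.

*Step 4. The two ends.* Clearly $\operatorname{Ind}0=0$. On the disc of radius $4$ about the origin the frame is the standard one, and $Q=q_j\otimes1$ preserves each sheet. By (1.3), $e_v(Q)$ is therefore within $n_0\varepsilon$ of the operator which equals $b_\infty+(b-b_\infty)q_j$ on $\ell_2(Z_j)\otimes e_v\otimes\mathbb C^2$ and equals $b_\infty$ on the orthogonal complement. Lemma 1.1 and (0.2) give $\operatorname{ind}_vQ=1$ for every good $v$. So $\operatorname{Ind}Q=1$, and by Step 3 a sequence as in the theorem cannot exist. $\square$

## 4. Completely complemented subspaces without cb-bases

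**Theorem 4.1.** *Let $2<p<\infty$. There is an operator space $X$ with the following properties.*

*(i) $X$ is isomorphic to $\ell_2$ as a Banach space, and has a completely unconditional finite dimensional decomposition.*

*(ii) $X$ and $X\oplus\ell_p$ are completely isomorphic to completely complemented subspaces of $X_{p,c_p}$.*

*(iii) $X$ cannot be paved by subspaces having bases with uniformly bounded cb-basis constants.*

*(iv) Neither $X$ nor $X\oplus\ell_p$ has a cb-basis.*

**Proof:** We choose systems $(\Sigma_n,H_n,N_n,Q_n)$ inductively, and write $d_n=|\Sigma_n|$. Given the systems with index less than $n$, let $B_n$ be the number $B$ belonging to $K=n$, and put
$$t_n=1+\sum_{l<n}d_l,\qquad\lambda_n=2^{-n}(B_nt_n)^{-1/2},\qquad\Theta_n=nt_n/\lambda_n .$$
Take the $n$th system from Theorem 3.1, applied with $(K,\Theta)=(n,\Theta_n)$.

Let $\mathcal Z$ be $\bigoplus H_n$, embedded in $C_p\oplus_p(\sum L_p(\Omega_n;R_p))_p$ by $h\mapsto(h,(\lambda_nW_n^{1/2}h^{(n)})_n)$. Thus, for $x_y\in S_p$,
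$$\Big\|\sum x_y\otimes e_y\Big\|^p=\Big\|\Big(\sum_yx_y^*x_y\Big)^{1/2}\Big\|_p^p+\sum_n\lambda_n^p\,\mathbb E\Big\|\Big(\sum_{y\in\Sigma_n}w_yx_yx_y^*\Big)^{1/2}\Big\|_p^p . \tag{4.1}$$
The Banach space norm of $\mathcal Z$ lies between $|h|$ and $2|h|$, and its basis is completely unconditional. By Proposition 1.2, the projection $\bigoplus Q_n$ has cb-norm at most $2$. Let $X$ be its range, and put $E_n=Q_nH_n$. This gives (i).

For (ii), let $\mathcal Y$ be the space of sequences of functions $g_n$ on $\Omega_n\times\{\pm1\}^{\Sigma_n}$, with the operator space structure given for $S_p$-valued functions by
$$\|(g_n)\|^p=\sum_n\|g_n\|_{L_p(S_p)}^p+\Big\|\Big(\sum_n\lambda_n^{-2}\,\mathbb Eg_n^*g_n\Big)^{1/2}\Big\|_p^p .$$
On the $n$th block define
$$Je_y=\lambda_nr_yf_y,\qquad Lg=\lambda_n^{-1}\sum_y\mathbb E(r_yf'_yg)\,e_y .$$
Then $LJ=1$. Both maps are bounded for the two column norms, because the $r_yf_y$ are orthogonal with bounded norms and the $r_yf_y'$ are orthonormal.

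By the noncommutative Khintchine inequality, the $L_p(S_p)$-norm of $\lambda_n\sum r_yf_yx_y$ is equivalent to the maximum of a column term and a row term. The column term is at most $2^{-n}$ times the column norm in (4.1). Since $w_y=1+f_y^2$ and $\mathbb Ef_y^2\ge1$, the row term is equivalent to the $n$th row norm in (4.1). Hence $J:\mathcal Z\to\mathcal Y$ is completely bounded. By Proposition 1.3, so is $L:\mathcal Y\to\mathcal Z$.

Insert between $J$ and $L$ the conditional expectations onto algebras with $m_n$ atoms of equal measure. If these algebras are fine enough, the composition is within $1/2$ of the identity in cb-norm. So the identity of $\mathcal Z$ factors completely through $X_{p,c_p}(\sigma)$, where $\sigma$ takes the value $\lambda_n^{-1}m_n^{1/p-1/2}$ exactly $m_n$ times for each $n$. We may assume that $\sigma\le1$ and $\sigma\to0$. The sum of the $2p/(p-2)$-th powers of its terms is $\sum\lambda_n^{-2p/(p-2)}=\infty$. Adjoining rapidly decreasing weights adds a summand $\ell_p$ and preserves these conditions. This proves (ii).

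For (iii) and (iv) we test operators on the elements $\sum e_{1i}\otimes h_i$. By (4.1),
$$\Big\|\sum_ie_{1i}\otimes h_i\Big\|^p=\|\mathbf h\|_p^p+\sum_l\lambda_l^pN_l(\mathbf h^{(l)})^p . \tag{4.2}$$
Suppose that the terms of $\mathbf g$ lie in a subspace of dimension at most $d_n$ and vanish on $\Sigma_n$. Then
$$N_l(\mathbf g^{(l)})\le B_l^{1/2}\min(d_l,d_n)^{1/2}\|\mathbf g\|_p .$$
By the choice of the $\lambda_l$ it follows that
$$\Big\|\sum_ie_{1i}\otimes g_i\Big\|\le2t_n\|\mathbf g\|_p . \tag{4.3}$$

Let $G\subset X$ be a finite dimensional space containing $E_n$, and let $S$ be a projection on $G$ with $\|S\|_{cb}\le K_0$. Let $\Pi_n$ be the coordinate projection onto $E_n$, and put
$$T=\Pi_nSQ_n,\qquad U=(1-\Pi_n)SQ_n,\qquad H'=U(H_n)\subset G,\qquad V=\Pi_nS|_{H'} .$$
Give $H'$ the $\ell_2$-norm. Since $S^2=S$, we have $T=T^2+VU$. By (4.2) and (4.3),
$$N_n(T\mathbf h)\le cK_0\big(N_n(\mathbf h)+\lambda_n^{-1}\|\mathbf h\|_p\big),$$
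$$\|U\mathbf h\|_2\le cK_0N_n(\mathbf h),\qquad N_n(V\mathbf g)\le cK_0t_n\lambda_n^{-1}\|\mathbf g\|_p .$$
If $n$ is large in terms of $K_0$ and $p$, the operator
$$\widetilde T=\begin{pmatrix}T&V\\U&0\end{pmatrix}$$
therefore shows that $T$ is $(n,\Theta_n)$-admissible.

If $G$ had a basis with cb-basis constant at most $K_0$, its partial sum projections would give a sequence of admissible operators from $0$ to $Q_n$ with rank one steps. This contradicts Theorem 3.1. We have proved (iii), and hence (iv) for $X$.

Suppose finally that $X\oplus\ell_p$ has a cb-basis. After a perturbation, $E_n$ lies in the span of an initial segment, and the partial sum projections $S$ have cb-norm at most $K_0$, independently of $n$. Define $T$ as before, and define $U$ and $V$ using only the part of the complement of $E_n$ which lies in $X$. Now
$$T=T^2+VU+V_1U_1,$$
where $U_1:H_n\to\ell_p$ and $V_1:\ell_p\to H_n$ have cb-norms at most $cK_0$.

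For a sequence $\mathbf a$ in $\ell_p$, Khintchine's inequality gives
$$\|V_1\mathbf a\|_2\le cK_0\Big\|\Big(\sum|a_i|^2\Big)^{1/2}\Big\|_p=cK_0\Big\|\sum e_{1i}\otimes a_i\Big\|_{S_p[\ell_p]} .$$
Together with (4.2) and $\lambda_nB_n^{1/2}\le1$, this yields
$$B_n^{1/2}\|V_1U_1\mathbf h\|_2\le cK_0^2\big(N_n(\mathbf h)+\lambda_n^{-1}\|\mathbf h\|_p\big).$$
Enlarge $H'$ by a copy of $H_n$ with weight $1$. Map into this copy by $B_n^{1/2}V_1U_1$, and back by $B_n^{-1/2}$ times the identity. For large $n$ the operator $T$ is again $(n,\Theta_n)$-admissible, and we reach the same contradiction. $\square$

**Corollary 4.2.** *For every $1<p<\infty$, $p\ne2$, the space $L_p([0,1];S_p)$ has Hilbertian and non-Hilbertian completely complemented subspaces without a cb-basis.*

**Proof:** For $p>2$ combine Theorem 4.1 with the complete complementation of $X_{p,c_p}$ in $L_p(C_p)$. For $p<2$ take duals, since the biorthogonal functionals of a cb-basis of a reflexive space form a cb-basis of its dual. $\square$

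## 5. Complemented subspaces of Banach spaces without bases

We now regard $H$ as a Banach space with the norm $N(h)$ of a one-term sequence. Its natural basis is $1$-unconditional, and $Q$ has norm at most $2$ by Proposition 1.2. The Khintchine–Kahane inequality, applied for each $\omega$, gives
$$N(\mathbf h)\le\Big(\mathbb E\,N\Big(\sum r_ih_i\Big)^p\Big)^{1/p}\le c\,N(\mathbf h), \tag{5.1}$$
where $c$ is bounded for $2<p\le3$. Hence every operator $T$ on this space satisfies $N(T\mathbf h)\le c\|T\|N(\mathbf h)$.

**Theorem 5.1.** *Let $1<p<\infty$, $p\ne2$. There are finite dimensional subspaces of $L_p$, complemented by projections of norm at most $c$, whose basis constants tend to infinity.*

**Proof:** By duality we may assume that $p>2$. Khintchine's inequality and Proposition 1.3 show that $h\mapsto\sum h(y)r_yf_y$ is a $c$-isomorphism of $(H,N)$ onto a $c$-complemented subspace of $L_p$. Thus $E=QH$ is also uniformly isomorphic to a uniformly complemented subspace.

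Take $H$ from Theorem 3.1 with $\Theta=1$. If $S$ is a projection on $E$ with $2c\|S\|\le K$, then $SQ$ is admissible, with $H'=0$. So the basis constant of $E$ is at least $K/2c$, and $K$ is arbitrary. $\square$

**Theorem 5.2.** *There is a superreflexive complex Banach space $Z$ with a $1$-unconditional basis, and a projection of norm at most $2$ on $Z$ whose range $Y$ has no Schauder basis. Moreover, $Y$ cannot be paved by subspaces with uniformly bounded basis constants.*

**Proof:** We again choose systems inductively, with $d_n=\dim H_n$. Given the earlier ones, choose $2<p_n\le3$ with
$$\Big(1+\sum_{l<n}d_l\Big)^{1/2-1/p_n}\le2 .$$
Apply Theorem 3.1 with the exponent $p_n$, with $K=n$, and with
$$\Theta_n=n\Big(1+\sum_{l<n}(B_ld_l)^{1/2}\Big).$$
Let $Z$ be the $\ell_2$-sum of the spaces $(H_n,N_n)$. It is a $2$-convex and $3$-concave lattice, so it is superreflexive. Let $Y$ be the range of $\bigoplus Q_n$, and put $E_n=Q_nH_n$.

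Each $(H_l,N_l)$ embeds isometrically into $L_{p_l}$, by means of Gaussian variables. By Lewis' theorem [Le], a $d$-dimensional subspace of $L_q$ is $d^{|1/2-1/q|}$-isomorphic to a Hilbert space. Applying this to each coordinate, we see that every subspace of $(\sum_{l>n}H_l)_2$ of dimension at most $d_n$ is $2$-isomorphic to a Hilbert space.

Let $G\subset Y$ be a finite dimensional space containing $E_1\oplus\dots\oplus E_n$, and let $S$ be a projection on $G$ with $\|S\|\le K_0$. Let $H''\subset G$ be the image of $S(E_n)$ under the coordinate projection onto the blocks $l>n$. Put
$$H'=E_1\oplus\dots\oplus E_{n-1}\oplus H''.$$
Give the first $n-1$ summands the $\ell_2$-norm, and give $H''$ a Hilbert norm with $|g|\le\|g\|\le2|g|$.

Define $T=\Pi_nSQ_n$, $U=(1-\Pi_n)SQ_n:H_n\to H'$ and $V=\Pi_nS|_{H'}$. As before, $T=T^2+VU$. By (5.1) there is an absolute constant $c$ such that
$$N_n(T\mathbf h)\le cK_0N_n(\mathbf h),\qquad\|U\mathbf h\|_2\le cK_0N_n(\mathbf h).$$
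The triangle inequality in $L_{p_n/2}$ gives
$$N_n(V\mathbf g)\le K_0\Big(\sum_i\|g_i\|^2\Big)^{1/2}\le2K_0\|\mathbf g\|_2+K_0\sum_{l<n}(B_ld_l)^{1/2}\|\mathbf g\|_{p_n} .$$
So $T$ is $(n,\Theta_n)$-admissible when $n$ is large in terms of $K_0$. By Theorem 3.1, $G$ has no basis with constant at most $K_0$. This proves the last assertion, and the perturbation remark in Section 0 shows that $Y$ has no basis. $\square$

**Remark 5.3.** Two questions are not settled here. The index changes sign under complex conjugation, so the argument does not give the real versions of Theorems 5.1 and 5.2. Also, the spaces of Theorem 4.1 have ordinary Schauder bases, while the exponent varies in Theorem 5.2. We do not know whether every complemented subspace of $S_p$ has a Schauder basis.
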